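\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tB}{\tilde B}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Hardy--Littlewood inequality on a solvable group]{The Hardy--Littlewood maximal inequality on a solvable group of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated solvable group of exponential growth, with a word metric whose Hardy--Littlewood maximal operator is of weak type $(1,1)$. Thus, among amenable groups, this inequality does not characterize polynomial growth. We also prove that the ball averages satisfy the pointwise ergodic theorem in $L^1$ in every probability-preserving action, although the balls are not F\o lner sets.

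The group consists of upper triangular $3\times 3$ matrices over $\F_2(t)$. The proof rests on a maximal inequality for sums of Radon-type averages on the Heisenberg group over a local field, which takes over the role of the missing spectral gap.
\end{abstract}
\maketitle

\section{Ball averages on amenable groups}

\subsection{Introduction}
Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $B_r$ be the closed ball of radius $r$ about the identity. The ball averages and the Hardy--Littlewood operator are
\[
\beta_rf(x)=\frac1{|B_r|}\sum_{\gamma\in B_r}f(x\gamma),\qquad \cM f=\sup_{r\ge0}\beta_r|f| .
\]
Fujiwara and Nevo \cite{FN} ask when $\cM$ is of weak type $(1,1)$, that is, when
\[
|\{\cM f>\lambda\}|\le C\lambda^{-1}\norm f_1\qquad(\lambda>0,\ f\in\ell^1(\Gamma)).
\]
The positive answers in the literature come from volume doubling or from spaces with a spectral gap. An amenable group of exponential growth has neither property. Our purpose is to show that the inequality can hold there all the same.

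\subsection{Evolution of the problem}

\subsubsection*{I. Polynomial growth}
Here the balls are doubling and asymptotically invariant. The arguments of Wiener \cite{Wi} and Calder\'on \cite{C53} give the weak-type inequality and the pointwise ergodic theorem in $L^1$; see \cite[\S5]{N06}.

\subsubsection*{II. Exponential growth with a spectral gap}
The inequality holds on symmetric spaces of non-compact type \cite{Str}, on harmonic $AN$ groups \cite{ADY}, on regular trees \cite{RT,NT}, and on non-elementary hyperbolic groups \cite{FN}. In each case the $L^2$-norms of the ball averages decay exponentially. (Harmonic $AN$ groups are solvable, but they are not unimodular.) The inequality need not pass to actions: Tao \cite{T} showed that the $L^1$ ergodic theorem fails for the free group.

\subsubsection*{III. Amenable groups of exponential growth}
Now every $\beta_r$ has norm one on $\ell^2(\Gamma)$. Weak-type inequalities are known for other averaging sets, such as tempered F\o lner sequences \cite{L} and certain rectangles in solvable Lie groups \cite{GGHM}. For balls, Fujiwara \cite{F} recently proved that $\cM$ is unbounded on $L^p$ for every finite $p$ on the lamplighter group and on $BS(1,n)$, with natural word metrics, and on $\mathrm{Sol}$.

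\subsection{The main results}
For a commutative ring $\Bbbk$, let $H(\Bbbk)=\Bbbk^3$ be the Heisenberg group, with product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
Put $\cO=\F_2[t,t^{-1},(1+t)^{-1}]$ and $A=\Z^3$. Let $a=(a^1,a^2,a^3)\in A$ act on $H(\cO)$ by
\[
(x,y,z)\mapsto(\xi x,\eta y,\xi\eta z),\qquad \xi=t^{-a^1}(1+t)^{-a^3},\quad \eta=t^{-a^2}(1+t)^{-a^3}.
\]
From now on
\[
\Gamma=H(\cO)\rtimes A .
\]
This is a group of upper triangular $3\times3$ matrices over $\F_2(t)$, so it is solvable and amenable.

\begin{thm}[Main Theorem I: the maximal inequality]\label{main}
The group $\Gamma$ has a finite symmetric generating set $S$ such that $|B_r|\asymp r^5\,2^{400r}$ for $r\ge1$, and such that $\cM$ is of weak type $(1,1)$.
\end{thm}

\begin{thm}[Main Theorem II: the ergodic theorem]\label{ergodic}
With this generating set, for every probability-preserving action of $\Gamma$ on $X$ and every $f\in L^1(X)$, the averages $\beta_rf$ converge almost everywhere and in $L^1$ to the conditional expectation of $f$ on the invariant sets.
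\end{thm}

To our knowledge, this is the first amenable group of superpolynomial growth whose word-metric balls are shown to satisfy either conclusion. Such examples are then plentiful.

\begin{cor}\label{product}
Every finitely generated solvable (respectively, amenable) group is a direct factor of a finitely generated solvable (respectively, amenable) group with a word metric for which $\cM$ is of weak type $(1,1)$.
\end{cor}

\subsection{The method}
We choose $S$ so that $B_r$ is essentially a union of about $r^5$ boxes of equal volume. The main factor of each box lies in a Heisenberg group over a local field. It has side lengths $2^u,2^v$ and central thickness $2^\ell$. Once the endpoint in $A$ is fixed, the radius prescribes only the sum $u+v+\ell$. Averaging over the center erases $\ell$, and with it the fine dependence on the radius. On the complementary frequencies, non-commutativity produces exponential decay in $u$. Proposition \ref{key} turns this decay into a weak-type estimate for a sum over $u$.

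Several ingredients are borrowed. Balancing an exceptional set against an $L^2$ estimate is the strategy of \cite{CR,STW} for rough operators and of \cite{NT,FN} for trees and groups. The decomposition in \S\ref{allscales} is of the type introduced by Gundy \cite{G}. The ring $\cO$ and its three valuations are those underlying Baumslag's group \cite{B,BNW}.

\subsection{Notation}
Haar measures are denoted by $m$. We write $\lesssim$ for inequality up to an absolute constant, and $\norm F_{1,\infty}=\sup_{\lambda>0}\lambda\, m\{|F|>\lambda\}$. We shall use
\begin{equation}\label{weak}
\begin{split}
\Big\|\sum_iF_i\Big\|_{1,\infty}&\le\Big(\sum_i\norm{F_i}_{1,\infty}^{1/2}\Big)^2,\\
\Big\|\sum_{i=1}^JF_i\Big\|_{1,\infty}&\lesssim\log(2+J)\sum_{i=1}^J\norm{F_i}_{1,\infty}.
\end{split}
\end{equation}
The first follows by dividing the level $\lambda$ in proportion to the square roots. The second is the lemma of Stein and Weiss \cite{SW}.

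\section{Boxes in the Heisenberg group}\label{boxes}

Let $\Bbbk$ be a non-archimedean local field with residue field $\F_2$, and let $H=H(\Bbbk)$. For $u,v,\ell\in\Z$ define the compact subgroups
\begin{gather*}
X_u=\{(x,0,0):|x|\le2^u\},\qquad Y_v=\{(0,y,0):|y|\le2^v\},\\
Z_\ell=\{(0,0,z):|z|\le2^\ell\},\qquad H_{u,v}=X_uY_vZ_{u+v}.
\end{gather*}
Normalize $m(H_{0,0})=1$. The \emph{box}
\[
X_uY_vZ_\ell=\{(x,y,z):|x|\le2^u,\ |y|\le2^v,\ |z-xy|\le2^\ell\}
\]
has measure $2^{u+v+\ell}$. We call $u+v-\ell$ its \emph{margin}.

Let $\sX_u,\sY_v,\sZ_\ell,\sH_{u,v}$ be the operators of averaging $f(g\,\cdot)$ over the corresponding subgroups. Each is a conditional expectation, hence an orthogonal projection on $L^2(H)$. The operators $\sZ_\ell$ commute with all the others, and $\sX_u\sY_v\sZ_\ell$ is the average over the box. ``Invariant'' will always mean right-invariant.

Let $\sX_p^\circ$ be the average over $X_p\setminus X_{p-1}$. Then $\sX_p^\circ\le2\sX_p$ on non-negative functions, and
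\begin{equation}\label{shells}
\sX_s=2^{s'-s}\sX_{s'}+\sum_{s'<p\le s}2^{p-s-1}\sX_p^\circ\qquad(s'\le s).
\end{equation}

\begin{lem}\label{heis}
\begin{enumerate}
\item $\sY_v\sX_p^\circ\sY_v=\sX_p^\circ\sY_v\sZ_{p+v}$. On non-negative functions this is at most $2\sH_{p,v}$.
\item If $c\le u+v$, then
\[
\norm{\sX_u\sY_v(I-\sZ_c)f}_2^2\le2^{c-u-v}\norm{\sX_{c-v}\sY_vf}_2^2\le 2^{c-u-v}\norm f_2^2 .
\]
\item If $\Delta\ge0$, $u'\le u-\Delta$ and $v'\le v$, then the box $X_uY_vZ_{u+v-\Delta}$ is invariant under $H_{u',v'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $(0,y,0)(x,0,0)(0,y',0)=(x,y+y',xy')$. Fix $x$ with $|x|=2^p$, and let $y,y'$ be independent and uniform in the ball of radius $2^v$. Then $y+y'$ and $xy'$ are independent, and uniform in the balls of radii $2^v$ and $2^{p+v}$.

(2) By (1), $\sY_v\sX_p^\circ\sY_v(I-\sZ_c)=0$ for $p>c-v$. Hence \eqref{shells} gives
\[
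\sY_v\sX_u\sY_v(I-\sZ_c)=2^{c-v-u}\,\sY_v\sX_{c-v}\sY_v(I-\sZ_c).
\]
Apply both sides to $f$ and pair with $f$.

(3) Right multiplication by $(x',y',z')\in H_{u',v'}$ changes $z-xy$ by $z'-x'(y+y')$. This has absolute value at most $2^{u'+v}\le2^{u+v-\Delta}$.
\end{proof}

We shall also use two kinds of automorphisms of $H$. The dilations $(x,y,z)\mapsto(\xi x,\eta y,\xi\eta z)$ shift the indices $u,v,\ell$. The flip $(x,y,z)\mapsto(y,x,xy-z)$ exchanges $X_u$ with $Y_u$ and preserves $Z_\ell$.

\section{Distributional inequality for sums of box averages}

The following estimate is the heart of the paper. The trivial bound for its left-hand side is $n\norm h_1$.

\begin{prop}\label{key}
Let $n\ge1$. Let $h_\tau$, $\tau\in\Z$, be non-negative bounded compactly supported functions on $H$, finitely many of them non-zero, each invariant under $Y_0$ and $Z_{-n}$. Put $h=\sum_\tau h_\tau$, and suppose that $\sZ_0h_\tau\le\Phi/n$ for all $\tau$. Then
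\[
\Big\|\sup_{\rho\in\Z}\sum_{u=1}^n\sX_uh_{\rho-u}\Big\|_{1,\infty}\lesssim\norm h_1+\norm\Phi_1 .
\]
\end{prop}

\begin{proof}
By homogeneity it suffices to estimate the set where the supremum exceeds $3$. Write $H_s=H_{s,0}$ and $\sH_s=\sH_{s,0}$. Let $D=\lceil\log_2(2n^3)\rceil$.

\smallskip
\emph{Step 1: a $Y_0$-invariant stopping time.}
Put $h^{(n)}=h$, and do the following for $u=n,n-1,\dots,1$. Among the cosets $Q=gH_s$ with $-n\le s\le0$ on which the average of $h^{(u)}$ exceeds $2^{u-s}$, select the maximal ones. They are disjoint. Set $U=u$ at those of their points where $U$ is not yet defined, and let $h^{(u-1)}$ be $h^{(u)}$ with its values on the selected cosets replaced by zero. At the end, set $U=0$ at all remaining points.

The function $U$ is invariant under $Y_0$ and $Z_{-n}$. By construction,
\begin{equation}\label{frost}
2^s\,\sH_s(h\one_{U\le k})\le2^{k+1}\qquad(0\le k<n,\ -n\le s\le0).
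\end{equation}
Let $\Omega_1$ be the union of the sets $QX_u$, where $Q$ is selected at stage $u$. Since $Q$ is $X_s$-invariant,
\[
m(QX_u)\le2^{u-s}m(Q)\le\int_Qh^{(u)}.
\]
The mass on the right is removed at stage $u$, so $m(\Omega_1)\le\norm h_1$. Moreover, if $U(g)\ge u\ge1$, then $gX_u\subset\Omega_1$.

\smallskip
\emph{Step 2: averages far beyond the stopping time.}
Let $1\le w\le n+D$ and $\varphi=h_\tau\one_{U<w-D}$. We claim that
\begin{equation}\label{deep}
\sX_w\varphi\le n^{-1}\sX_w\Phi+|\sX_w(I-\sZ_0)\varphi|,\qquad
\norm{\sX_w(I-\sZ_0)\varphi}_2^2\le n^{-2}\norm{h_\tau}_1 .
\end{equation}
The first inequality follows from $\sZ_0\varphi\le\Phi/n$.

For the second, put $k=w-D-1<n$. We may assume $k\ge0$, since otherwise $\varphi=0$. As $\varphi$ is invariant under $Y_0$ and $Z_{-n}$, we have $\sY_0\sX_{-n}\varphi=\sH_{-n}\varphi$. By \eqref{shells}, Lemma \ref{heis}(1) and \eqref{frost},
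\[
\norm{\sX_0\varphi}_2^2=\langle\varphi,\sY_0\sX_0\sY_0\varphi\rangle\le\sum_{s=-n}^02^s\langle\varphi,\sH_s\varphi\rangle\le(n+1)2^{k+1}\norm\varphi_1 .
\]
Lemma \ref{heis}(2) gains a further factor $2^{-w}$, and $(n+1)2^{-D}\le n^{-2}$. This proves \eqref{deep}.

\smallskip
\emph{Step 3: the decomposition.}
Let $V(g)$ be the largest $u\in[1,n]$ with $\sX_uh(g)>1$. Let $W(g)$ be the largest $u\in[1,n+D]$ with $\sH_u\Phi(g)>1$. Each is set to $0$ if there is no such $u$. The function $W$ is $Y_0$-invariant, but $V$ need not be.

By Doob's inequality, $\Omega_2=\{V\ge1\}\cup\{W\ge1\}$ has measure at most $\norm h_1+\norm\Phi_1$. If $\max(V,W)(g)\ge u\ge1$, then $gX_u\subset\Omega_2$. Put
\[
\varphi_{\rho,u}=h_{\rho-u}\,\one_{u-D\le U<u}\,\one_{\max(V,W)<u}.
\]
Outside $\Omega_1\cup\Omega_2$ we then have
\begin{align*}
\sX_uh_{\rho-u}&=\sX_u(h_{\rho-u}\one_{U<u-D})+\sX_u\varphi_{\rho,u}\\
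&\le\sX_u(h_{\rho-u}\one_{U<u-D})+\sX_{u+D}(h_{\rho-u}\one_{U<u})+(\sX_u-\sX_{u+D})\varphi_{\rho,u}.
\end{align*}
Apply \eqref{deep} to the first two terms, with $w=u$ and $w=u+D$, and sum over $u$. Outside $\Omega_1\cup\Omega_2$ this gives
\[
\sum_{u=1}^n\sX_uh_{\rho-u}\le L+E_\rho+\Theta_\rho,\qquad \Theta_\rho=\sum_{u=1}^n(\sX_u-\sX_{u+D})\varphi_{\rho,u}.
\]
Here $L=n^{-1}\sum_u(\sX_u+\sX_{u+D})\Phi$ does not depend on $\rho$, and $\norm L_1\le2\norm\Phi_1$. The function $E_\rho$ is the sum of the $2n$ error terms from \eqref{deep}, so Cauchy--Schwarz gives $\sum_\rho\norm{E_\rho}_2^2\le4\norm h_1$. By Chebyshev's inequality, it remains to prove that
\begin{equation}\label{theta}
\sum_\rho\norm{\Theta_\rho}_2^2\lesssim\norm h_1 .
\end{equation}

\smallskip
\emph{Step 4: averages close to the stopping time.}
The projections $\sX_s-\sX_{s+1}$ are mutually orthogonal, and $\sX_u-\sX_{u+D}$ is their sum over $u\le s<u+D$. Let $\psi_{\rho,s}$ and $\chi_{\rho,s}$ be the sums of $\varphi_{\rho,u}$ and of $h_{\rho-u}$, respectively, over $u\in(s-D,s]\cap[1,n]$. Then
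\begin{equation}\label{pairs}
\norm{\Theta_\rho}_2^2\le\sum_s\langle\psi_{\rho,s},\sX_s\psi_{\rho,s}\rangle\le\sum_{u=1}^n\sum_{s=u}^{u+D-1}\langle\varphi_{\rho,u},\sX_s\chi_{\rho,s}\rangle .
\end{equation}
The function $\chi_{\rho,s}$ is $Y_0$-invariant, and it satisfies $\chi_{\rho,s}\le h$ and $\sZ_0\chi_{\rho,s}\le D\Phi/n$.

Let $N=1+\max(V,W)$. At a point where $\varphi_{\rho,u}\ne0$ we have $N\le u\le s$ and $\sX_Nh\le1$. Thus \eqref{shells} gives, at such a point,
\[
\sX_s\chi_{\rho,s}\le2^{N-s}+\sum_{p=1}^s2^{p-s-1}\,\one_{W<p}\,\sX_p^\circ\chi_{\rho,s}.
\]
After summation over $\rho$, the first term contributes to \eqref{pairs} at most
\[
\int h\sum_{u\ge N}\sum_{s\ge u}2^{N-s}=4\norm h_1 .
\]
In the remaining terms we discard the condition on $V$. The function
\[
\kappa=h_{\rho-u}\one_{u-D\le U<u}\one_{W<p}
\]
dominates $\varphi_{\rho,u}\one_{W<p}$ and is $Y_0$-invariant. So Lemma \ref{heis}(1) applies:
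\[
\langle\kappa,\sX_p^\circ\chi_{\rho,s}\rangle=\langle\kappa,\sY_0\sX_p^\circ\sY_0\chi_{\rho,s}\rangle\le2\langle\kappa,\sH_p\chi_{\rho,s}\rangle\le\frac{2D}n\langle\kappa,\sH_p\Phi\rangle\le\frac{2D}n\norm\kappa_1 .
\]
The weights $2^{p-s-1}$ have sum at most $1$. There are $D$ values of $s$ for each $u$, and each point satisfies $u-D\le U<u$ for at most $D$ values of $u$. These terms therefore contribute at most $2D^3n^{-1}\norm h_1\lesssim\norm h_1$ in total. This proves \eqref{theta}.
\end{proof}

\section{Growth and shape of the balls}

\subsection{The generating set}
Let $\Bbbk_1,\Bbbk_2,\Bbbk_3$ be the completions of $\F_2(t)$ at the places $t$, $1+t$ and $\infty$. Put
\[
N_p=H(\Bbbk_p),\qquad N=N_1\times N_2\times N_3,\qquad G=N\rtimes A.
\]
Write $|\xi|_p=2^{\alpha_p(a)}$ and $|\eta|_p=2^{\beta_p(a)}$. Thus
\[
(\alpha_1,\beta_1)=(a^1,a^2),\quad(\alpha_2,\beta_2)=(a^3,a^3),\quad(\alpha_3,\beta_3)=(-a^1-a^3,-a^2-a^3).
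\]
Since $\sum_p\alpha_p=\sum_p\beta_p=0$, the group $G$ is unimodular. Put
\[
K_p(a)=H_{\alpha_p(a),\beta_p(a)}\subset N_p,\qquad K(a)=\prod_pK_p(a),\qquad K=K(0).
\]
Then $K(a)=aKa^{-1}$ and $m(K)=1$.

Embed $\Gamma$ diagonally in $G$. By partial fractions, every element of $\prod_p\Bbbk_p$ differs from an element of $\cO$ by an element which is integral at all three places. Applying this first to $x,y$ and then to $z$ gives $N=H(\cO)K$, and so $G=\Gamma K$. Also $\Gamma\cap K=H(\F_2)$ has order $8$.

Let $\Sigma=\{0,\pm s_0,\dots,\pm s_5\}\subset A$, where
\begin{align*}
s_0&=(0,0,100),&s_1&=(1,1,99),&s_2&=(-4,8,97),\\
s_3&=(-4,4,99),&s_4&=(-1,-1,100),&s_5&=(-2,-1,100).
\end{align*}
The differences $s_1-s_0$, $s_4-s_0$ and $s_5-s_0$ generate $A$. Define
\[
S=\Gamma\cap K\Sigma K,\qquad\tB_r=(K\Sigma K)^r\quad(r\ge1).
\]
The set $S$ is finite and symmetric. Writing each partial product of a word as an element of $\Gamma K$ shows that $S^r=\Gamma\cap\tB_r$. The groups $K(a)$ generate $N$, so the sets $\tB_r$ exhaust $G$. Hence $S$ generates $\Gamma$, and
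\begin{equation}\label{balls}
B_r=\Gamma\cap\tB_r,\qquad|B_r|=8\,m(\tB_r).
\end{equation}

\subsection{Paths and boxes}
A \emph{path} of length $r$ from $a$ to $b$ is a sequence $a=a_0,a_1,\dots,a_r=b$ whose steps $a_k-a_{k-1}$ lie in $\Sigma$. Its \emph{product set} is
\[
\Pi=K(a_0)K(a_1)\cdots K(a_r)=\Pi_1\times\Pi_2\times\Pi_3\subset N .
\]
The set $a\tB_r$ is the union of the sets $\Pi\cdot b$ over all paths of length $r$ starting at $a$.

A step is \emph{forward} if it is some $s_i$, and \emph{backward} if it is some $-s_i$. A path is \emph{forward} if it has at least as many forward steps as backward ones. Reversing a path replaces $\Pi$ by $\Pi^{-1}$, and either a path or its reverse is forward.

To a forward path we attach the integers
\[
u=\max_k\alpha_1(a_k),\qquad v=\max_k\beta_1(a_k),\qquad\ell=\max_{i\le j}\big(\beta_1(a_i)+\alpha_1(a_j)\big)\le u+v .
\]
For $e_p\ge0$ put $P_p(c)=H_{\alpha_p(c)+e_p,\,\beta_p(c)+e_p}\subset N_p$. Let $e_2,e_3\ge0$ be the least integers such that $K_2(a_k)\subset P_2(b)$ and $K_3(a_k)\subset P_3(a)$ for all $k$.

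For a product $(x,y,z)$ of elements $(x_k,y_k,z_k)$ we have $z-xy=\sum_kz_k-\sum_{i\le j}x_jy_i$. Therefore
\begin{equation}\label{contain}
\Pi\subset\Xi:=X_uY_vZ_\ell\times P_2(b)\times P_3(a).
\end{equation}
Define the \emph{deficiency} $d$ of the path by $m(\Xi)=2^{400r-d}$. Translating the path changes neither $d$ nor $e_2,e_3$.

Let $\Lambda:\Z^6\to\Z^6$ be the injective linear map
\[
\Lambda(n_0,\dots,n_5)=\Big(\sum_in_is_i,\ \ n_1,\ \ n_1+8n_2+4n_3,\ \ 2n_1+4n_2\Big).
\]

\begin{lem}\label{shape}
For a forward path starting at $0$ we have $d\ge0$ and $e_2,e_3\le105d$. Its steps can be labelled \emph{good} or \emph{bad} so that the following hold.
\begin{enumerate}
\item At most $d$ steps are bad, and every good step is forward.
\item If $n_i$ is the number of good steps equal to $s_i$, then
\[
(b,u,v,\ell)=\Lambda(n_0,\dots,n_5)+O(d).
\]
In particular, $|u-v|\le2(u+v-\ell)+O(d)$.
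\item The good steps which precede a good step $s_1$ are equal to $s_0$ or $s_1$. Those which follow a good step $s_4$ are equal to $s_0$, $s_4$ or $s_5$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the $k$-th step as $(\sigma_k^1,\sigma_k^2,\sigma_k^3)$. Let the maxima defining $u,v,\ell,e_2,e_3$ be attained at the times $k_u$, $k_v$, $i\le j$, $k_2$, $k_3$. For a suitable $\iota\in\{1,2\}$ we have $400r-d=\sum_k\theta_k$, where
\begin{gather*}
\theta_k=c_k\sigma_k^1+c_k'\sigma_k^2+4\cdot\one_{k\le k_2}\sigma_k^3-4\cdot\one_{k\le k_3}(\sigma_k^3+\sigma_k^\iota),\\
c_k=\one_{k\le k_u}+\one_{k\le j},\qquad c_k'=\one_{k\le k_v}+\one_{k\le i}.
\end{gather*}
Since $i\le j$, the pair $(c_k,c_k')$ is never $(0,2)$. By inspection, every forward step $\sigma$ satisfies $93\le\sigma^3+\sigma^\iota\le105$ and
\[
-8\le c_k\sigma^1+c_k'\sigma^2\le400-4\sigma^3\le12 .
\]
The middle inequality is an equality exactly in the following cases:
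\begin{equation}\label{table}
\begin{array}{c|ccccc}
\sigma&s_0&s_1&s_2&s_3&s_4,\ s_5\\ \hline
(c_k,c_k')&\text{any}&(2,2)&(1,2)&(1,2)\text{ or }(0,1)&(0,0)
\end{array}
\end{equation}

Suppose first that $k_3>k_2$. Then $\theta_k\le28$ for forward steps and $\theta_k\le428$ for backward steps. The path is forward, so $\sum\theta_k\le228r$ and $d\ge172r$. We label all steps bad, and the assertions are trivial.

Now suppose that $k_3\le k_2$. Then $\theta_k\le400$ for forward steps and $\theta_k\le40$ for all other steps. Call a step good if $\theta_k=400$. This gives $d\ge0$ and (1). Only backward steps make positive contributions to $e_2$ and $e_3$, each at most $105$, so $e_2,e_3\le105d$.

Every good step appears in \eqref{table}. As $c_k$ and $c_k'$ are non-increasing, (3) follows. If $(c_k,c_k')=(1,2)$, then $k_u<k\le\min(k_v,i,j)$. If $(c_k,c_k')=(0,1)$, then $\max(k_u,i,j)<k\le k_v$. Hence the good steps $s_1,s_2,s_3$ contribute $(1,1,2)$, $(0,8,4)$, $(0,4,0)$ respectively to $(u,v,\ell)$, and the other good steps contribute nothing. This proves the first statement of (2). The second follows from
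\[
u-v=-8n_2-4n_3+O(d),\qquad u+v-\ell=4n_2+4n_3+O(d).\qedhere
\]
\end{proof}

\begin{prop}\label{growth}
We have $m(\tB_r)\asymp r^52^{400r}$. The part of $\tB_r$ lying over any one $b\in A$ has measure $\lesssim r^22^{400r}$.
\end{prop}

\begin{proof}
Given $b,d,e_2,e_3$, there are $O(r^2)$ choices of $(u,v)$, and these determine $\ell$. There are $O(r^3)$ choices of $b$. Summing $2^{400r-d}$ over all the parameters, and using inversion for the paths which are not forward, gives both upper bounds.

For the lower bound, let $n_i\ge0$ with $\sum n_i=r$. Starting at $0$, take $n_1$ steps $s_1$, then $n_2$ steps $s_2$, and so on up to $s_5$, and finally $n_0$ steps $s_0$. Put $(b,u,v,\ell)=\Lambda(n_0,\dots,n_5)$. The groups $K_1(a_k)$ at the times $n_1$, $n_1+n_2$ and $n_1+n_2+n_3$ contain $X_u$, $Z_\ell$ and $Y_v$ respectively. So
\[
\Pi\supset X_uY_vZ_\ell\times K_2(b)\times K_3(0),
\]
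a set of measure $2^{400r}$. One eighth of it has $|x|=2^u$, $|y|=2^v$ and $|z-xy|=2^\ell$ in the first factor. Since $\Lambda$ is injective, these subsets, multiplied by $b$, are pairwise disjoint. Thus $m(\tB_r)\ge\frac18\binom{r+5}5\,2^{400r}$.
\end{proof}

\section{Proof of the maximal inequality for ball averages}

We prove that the maximal operator associated with the sets $\tB_r$ is of weak type $(1,1)$ on $G$. Applying this to $\sum_\gamma|f(\gamma)|\one_{\gamma K}$, and using \eqref{balls} and Proposition \ref{growth}, gives Theorem \ref{main}.

It suffices to treat non-negative compactly supported $K$-invariant functions $f$ on $G$. Put $f_b(\omega)=f(\omega b)$ for $\omega\in N$ and $b\in A$. Then $f_b$ is $K(b)$-invariant.

\subsection{Reduction to box averages}
Fix $d,e_2,e_3$. Let $T_rf(\omega a)$ be $r^{-5}$ times the sum of the averages of $f_b$ over $\omega\Xi$. The sum runs over the distinct pairs $(b,\Xi)$ which arise from forward paths of length $r$ from $a$ to $b$ with these three parameters. Define $T_r'f(\omega a)$ in the same way, using forward paths from $b$ to $a$ and the sets $\omega\Xi^{-1}$.

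By \eqref{contain} and Proposition \ref{growth}, the average of $f$ over $g\tB_r$ is
\[
\lesssim\sum_{d\ge0}\ \sum_{e_2,e_3\le105d}2^{-d}\,(T_rf+T_r'f)(g).
\]
In view of \eqref{weak}, it is enough to show that
\begin{equation}\label{goal}
\big\|\sup_rT_rf\big\|_{1,\infty}+\big\|\sup_rT_r'f\big\|_{1,\infty}\lesssim(1+d)^3\norm f_1 .
\end{equation}

The two operators can be treated together. For $T_r$, replace $f_b$ by its average over $P_2(b)$, freeze the $N_2$-coordinate, and put $p=3$. For $T_r'$, replace $f_b$ by its average over $P_3(b)$, freeze the $N_3$-coordinate, and put $p=2$. In this second case, also apply the flip to $N_1$, exchanging the names of $u,v$ and of $\alpha_1,\beta_1$.

In both cases $f$ is now a function on $N'\times A$, where $N'=N_1\times N_p$, and $f_b$ is invariant under $K'(b)=K_1(b)\times K_p(b)$. If $\sP_a$ denotes the average over $P_p(a)$, the operator takes the form
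\begin{equation}\label{model}
T_rf(\cdot,a)=r^{-5}\sum_{(b,u,v,\ell)}\sP_a\sX_u\sY_v\sZ_\ell f_b .
\end{equation}

Let $R$ be the power of $2$ with $R\le r<2R$. There are an absolute constant $C_0$ and numbers $J(a,b)$, $J'(a,b)$, independent of $r$, such that every term of \eqref{model} satisfies the following.
\begin{enumerate}
\item[(a)] $u+v+\ell=400r-J(a,b)$, and $0\le u+v-\ell\le C_0R$.
\item[(b)] $|u-v-J'(a,b)|\le2(u+v-\ell)+C_0d$.
\item[(c)] $(b,u,v)$ belongs to the set $\cD_R(a)$ defined by $|b-a|_\infty\le C_0R$ and
\begin{align*}
\alpha_1(b)&\le u\le\alpha_1(a)+C_0R,&\beta_1(b)&\le v\le\beta_1(a)+C_0R,\\
\alpha_p(b)&\le\alpha_p(a)+e_p,&\beta_p(b)&\le\beta_p(a)+e_p .
\end{align*}
\end{enumerate}
Condition (b) is Lemma \ref{shape}(2), and the others follow from the definitions.

Each pair $(a,b)$ has $O(R^2)$ terms, so the operators $T_r$ are uniformly bounded on $L^1$ and on $L^\infty$. The radii $r\lesssim(1+d)^3$ are therefore acceptable in \eqref{goal}. From now on we assume that $R$ is large, and that $d\le R^{1/3}$ and $e_p\le R$. All constants below are independent of $d,e_2,e_3$.

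\subsection{One dyadic range of radii}
Let $T_r^{<\Delta}$ be the part of \eqref{model} in which the margin is less than $\Delta$.

\begin{prop}\label{single}
For $\sqrt R\le\Delta\lesssim R$,
\[
\Big\|\sup_{R\le r<2R}T_r^{<\Delta}f\Big\|_{1,\infty}\lesssim(\Delta/R)^{1/2}\norm f_1 .
\]
\end{prop}

\begin{proof}
Let $\mu_0$ be the least power of $2$ with $\mu_0\ge R^{1/3}$. By (a) and (b), for given $r,a,b$ there are $O(\mu_0^2)$ terms with margin less than $\mu_0$. Even after summation over $r$, these terms have $L^1$-norm
\[
\lesssim R\cdot R^{-5}\cdot R^3\mu_0^2\norm f_1\lesssim R^{-1/3}\norm f_1 .
\]

Now let $\mu\in[\mu_0,\Delta)$ be a power of $2$, and consider the terms with margin in $[\mu,2\mu)$. Fix $a$. Partition the $(u,v)$-plane into squares
\[
q=(u_0,u_0+\mu/4]\times(v_0,v_0+\mu/4].
\]
Let $A_q$ be the set of those $b$ which occur with $(u,v)\in q$, for some $r\in[R,2R)$. Only $O((R/\mu)^2)$ of these sets are non-empty. By (b), each $b$ belongs to $O(R/\mu)$ of them.

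Fix $q$, and put $c=u_0+v_0$ and $n=2\mu$. The terms with $(u,v)\in q$ have $c-n<\ell\le c$. Let $v$ range over $(v_0,v_0+\mu/4]$ and $\ell$ over $(c-n,c]$, and define
\[
h_\tau=R^{-5}\sum_{b\in A_q}\ \sum_{v+\ell+J(a,b)=\tau}\sY_v\sZ_\ell\sP_af_b,\qquad
\Phi=nR^{-5}\sum_{b\in A_q}\sum_v\sY_v\sZ_c\sP_af_b .
\]
By (a), the part of $T_rf(\cdot,a)$ under consideration is at most
\[
\sum_{u=u_0+1}^{u_0+n}\sX_uh_{400r-u}.
\]
The functions $h_\tau$ are invariant under $Y_{v_0}$ and $Z_{c-n}$. Since $\tau,b,v$ determine $\ell$, we have $\sZ_ch_\tau\le\Phi/n$.

After a dilation taking $(u_0,v_0,c)$ to $(0,0,0)$, Proposition \ref{key} applies for each value of the $N_p$-coordinate. So the supremum over $r$ of this part has weak norm on $N'$
\[
\lesssim\sum_\tau\norm{h_\tau}_1+\norm\Phi_1\lesssim R^{-5}\mu^2\sum_{b\in A_q}\norm{f_b}_1 .
\]
Sum over $q$ by the second inequality in \eqref{weak}. Then sum over $a$; these terms live on disjoint sets. The terms with margin in $[\mu,2\mu)$ thus have a maximal function of weak norm
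\[
\lesssim\log(2+R/\mu)\cdot R^{-5}\mu^2\cdot\frac R\mu\cdot R^3\norm f_1\lesssim(\mu/R)^{1/2}\norm f_1 .
\]
Finally, sum over $\mu$ by the first inequality in \eqref{weak}.
\end{proof}

\subsection{Averages which do not depend on the radius}
For an integer $\Delta\ge0$ put
\[
\nu_R^\Delta f(\cdot,a)=R^{-5}\sum_{(b,u,v)\in\cD_R(a)}\sP_a\sX_u\sY_v\sZ_{u+v-\Delta}f_b .
\]

\begin{lem}\label{low}
\begin{enumerate}
\item For $R\le r<2R$ and $f\ge0$,
\[
T_rf\le T_r^{<\Delta}f+\nu_R^\Delta f+E_r^\Delta f,
\]
where $E_r^\Delta$ is a linear operator with $\norm{E_r^\Delta}_{2\to2}\lesssim2^{-\Delta/2}$.
\item $\norm{\nu_R^\Delta-\nu_R^0}_{2\to2}\lesssim1/R$.
\item $\norm{\sup_R\nu_R^0|f|}_2\lesssim\norm f_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a term with margin at least $\Delta$, write $\sZ_\ell=\sZ_c+(I-\sZ_c)\sZ_\ell$ with $c=u+v-\Delta$. For given $r$ and $a$, each triple $(b,u,v)$ occurs at most once, so the first parts add up to at most $\nu_R^\Delta f$. The second parts are estimated by Lemma \ref{heis}(2).

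(2) The projections $\mathsf D_c=\sZ_{c-1}-\sZ_c$ are mutually orthogonal and commute with $\sX_u\sY_v$. By Lemma \ref{heis}(2), $\norm{\sX_u\sY_v\mathsf D_c}\le2^{(c-u-v)/2}$ for $c\le u+v$. For fixed $a,b,v$, the sum over $u$ in $\nu_R^\Delta-\nu_R^0$ is $\sP_a$ composed with
\[
\sum_c\mathsf D_c\sum_{u:\ 0\le u+v-c<\Delta}\sX_u\sY_v .
\]
This operator is block diagonal, with norm at most $\sum_{i\ge0}2^{-i/2}$. There are $O(R)$ values of $v$ and $O(R^3)$ values of $b-a$.

(3) Each operator $\sP_a\sX_u\sY_v\sZ_{u+v}$ is dominated by one fixed composition of six martingale maximal operators, three on $N_1$ and three on $N_p$. What remains is dominated by the Hardy--Littlewood operator on $\Z^3$.
\end{proof}

\subsection{All radii}\label{allscales}
Use the standard dyadic intervals in $\Z$, together with the system in which the intervals of length $2^k$ are shifted by $\sum_{i<k,\ i\text{ even}}2^i$. Taking products gives eight nested systems of dyadic cubes in $A$. For every $a$ and $R$, one of them has a cube of side between $R$ and $O(R)$ which contains $\{b:|b-a|_\infty\le C_0R\}$. Assign each pair $(a,R)$ to such a system. We may fix one system, and consider only the pairs assigned to it.

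For a cube $Q$ of side $2^k$, let $K'(Q)=H_{u_Q,v_Q}\times H_{u_Q',v_Q'}\subset N'$. Here $u_Q,v_Q,u_Q',v_Q'$ are the maxima over $Q$ of $\alpha_1,\beta_1,\alpha_p,\beta_p$, each increased by $(C_0+1)2^k$. A \emph{tile of level} $k$ is a set $\omega K'(Q)\times Q$. The tiles form nested partitions of $N'\times A$. Let $\E_k$ be the conditional expectation on the tiles of level $k$. With $C_1$ an absolute constant, we have two facts.
\begin{enumerate}
\item[(T1)] A tile of level $k+1$ over $Q$ has measure at most $2^{C_12^k}m(K'(b))$, for every $b\in Q$.
\item[(T2)] If $R=2^j\le r<2R$, then $T_rf(\omega,a)$ depends only on the values of $f$ on the tile of level $j+C_1$ containing $(\omega,a)$.
\end{enumerate}

\begin{lem}\label{cancel}
If $\E_{k+1}\varphi=0$ and $2^k\le\Delta\lesssim R$, then $\norm{\nu_R^\Delta\varphi}_1\lesssim(\Delta/R)\norm\varphi_1$.
\end{lem}

\begin{proof}
We may assume that $\varphi$ is supported on one tile of level $k+1$, over a cube $Q$. Call $(a,u,v)\in\Z^5$ \emph{regular} if $(b,u,v)\in\cD_R(a)$ for all $b\in Q$, and in addition
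\[
u\ge u_Q+\Delta,\qquad v\ge v_Q,\qquad P_p(a)\supset H_{u_Q',v_Q'}.
\]
For a regular triple, Lemma \ref{heis}(3) shows that $\sP_a\sX_u\sY_v\sZ_{u+v-\Delta}$ is unchanged when it is preceded by averaging over $K'(Q)$. Hence it annihilates $\sum_{b\in Q}\varphi_b$.

Any other triple which contributes lies in a region of diameter $O(R)$, within distance $O(\Delta)$ of one of the boundedly many hyperplanes given by the inequalities in (c). There are $O(\Delta R^4)$ such triples, and each contributes at most $R^{-5}\norm\varphi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By homogeneity, it suffices to show that $\sup_rT_rf$ exceeds a suitable absolute constant only on a set of measure $\lesssim\norm f_1$.

Let $\Omega$ be the union of the maximal tiles on which the average of $f$ exceeds $1$. Then $m(\Omega)\le\norm f_1$. Let $f^{(k)}$ be the restriction of $f$ to those maximal tiles which have level $k$. Since $f_b$ is $K'(b)$-invariant, (T1) gives
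\[
f\lesssim1\ \text{ outside }\Omega,\qquad f^{(k)}\le2^{C_12^k}.
\]
Put $g^{(k)}=\E_{k+1}f^{(k)}$ and $g=\sum_kg^{(k)}$. On the support of $g^{(k)}$ we have $\E_{k+1}f\le1$. Therefore
\begin{equation}\label{gundy}
\sum_k\|g^{(k)}\|_2^2\le\norm g_2^2\le2\sum_k\Big\langle g^{(k)},\E_{k+1}\sum_{k'\le k}f^{(k')}\Big\rangle\le2\norm f_1 .
\end{equation}

Let $R=2^j\le r<2R$. By (T2), only the functions $f^{(k)}$ with $k\le j+C_1$ contribute to $T_rf$ outside $\Omega$. For such $j,k$ put
\[
\Delta=\Delta(j,k)=\lceil C_22^{(j+k)/2}\rceil,
\]
where $C_2\ge1$ is an absolute constant so large that $\Delta\ge2C_12^k$. Then $\sqrt R\le\Delta\lesssim R$ and $\Delta/R\lesssim2^{-(j-k)/2}$. Lemma \ref{low}(1) gives, outside $\Omega$,
\begin{multline*}
T_rf\le O(1)+\nu_R^0g+\sum_{k\le j+C_1}\Big(T_r^{<\Delta}f^{(k)}+|E_r^\Delta f^{(k)}|\\
+|\nu_R^\Delta(f^{(k)}-g^{(k)})|+|(\nu_R^\Delta-\nu_R^0)g^{(k)}|\Big).
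\end{multline*}
We estimate the supremum over $r$ of each of the five non-constant terms.

\emph{The term $\nu_R^0g$.} Its supremum has squared $L^2$-norm $\lesssim\norm f_1$, by Lemma \ref{low}(3) and \eqref{gundy}.

\emph{The terms $T_r^{<\Delta}f^{(k)}$.} Fix $s=j-k\ge-C_1$. By Proposition \ref{single} and a union bound over $j$, the supremum over $j$ and $r$ of the terms with this $s$ has weak norm
\[
\lesssim2^{-s/4}\sum_k\|f^{(k)}\|_1\le2^{-s/4}\norm f_1.
\]
These bounds can be summed over $s$ by \eqref{weak}.

\emph{The terms $E_r^\Delta f^{(k)}$.} We have
\[
\|E_r^\Delta f^{(k)}\|_2^2\lesssim2^{-\Delta+C_12^k}\|f^{(k)}\|_1\le2^{-\sqrt R/2}\|f^{(k)}\|_1.
\]
Applying Cauchy--Schwarz in $k$ and summing over all $r$, we get a squared $L^2$-norm $\lesssim\sum_j(j+1)2^j2^{-2^{j/2}/2}\norm f_1\lesssim\norm f_1$.

\emph{The terms $\nu_R^\Delta(f^{(k)}-g^{(k)})$.} By Lemma \ref{cancel}, their sum over all $j$ and $k$ has $L^1$-norm
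\[
\lesssim\sum_k\sum_{j\ge k-C_1}2^{-(j-k)/2}\|f^{(k)}\|_1\lesssim\norm f_1.
\]

\emph{The terms $(\nu_R^\Delta-\nu_R^0)g^{(k)}$.} By Lemma \ref{low}(2), Cauchy--Schwarz in $k$, and \eqref{gundy}, the supremum has squared $L^2$-norm $\lesssim\sum_j(j+1)4^{-j}\norm f_1\lesssim\norm f_1$.

Chebyshev's inequality now yields \eqref{goal}, and Theorem \ref{main} follows.
\end{proof}

\section{The pointwise ergodic theorem}

\subsection{Partial invariance of the balls}
Call a forward path of length $r$ starting at $0$ \emph{typical} if $d\le r^{1/4}$, and $n_i\ge r^{3/4}$ for all $i$ in the notation of Lemma \ref{shape}. Let $\cT_r\subset\tB_r$ be the union of the sets $\Pi\cdot b$ over the typical paths. For large $r$, let $\mu_r^+$ and $\mu_r^-$ be the normalized Haar measures on $\cT_r$ and $\cT_r^{-1}$. Consider the closed normal subgroups $N^+=N_1N_3$ and $N^-=N_1N_2$ of $G$.

\begin{lem}\label{invariance}
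As $r\to\infty$, the following hold.
\begin{enumerate}
\item The normalized Haar measure on $\tB_r$ differs from $\frac12(\mu_r^++\mu_r^-)$ by $o(1)$ in total variation.
\item The measure $\mu_r^\pm$ is eventually right-invariant under any given element of $N^\pm$.
\item Left translation by any given element of $A$ changes the image of $\mu_r^\pm$ in $G/N^\pm$ by $o(1)$ in total variation.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{shape}, the forward paths of deficiency $d$ with some $n_i<r^{3/4}$ give rise to $O((1+d)^9r^{19/4})$ pairs $(b,\Xi)$. By the count in Proposition \ref{growth}, those with $d>r^{1/4}$ also cover a set of measure $o(m(\tB_r))$. Finally, $b^3>0$ on $\cT_r$ and $b^3<0$ on $\cT_r^{-1}$. This proves (1).

Consider a typical path, and let $i\in\{0,1,4\}$. There is a run of consecutive good steps containing at least $r^{1/2}/2$ steps $s_i$. Choose a time $t_i$ which divides these steps as evenly as possible and is followed by one of them.

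The bad steps change each coordinate by $O(r^{1/4})$ in total. Every good step enlarges $K_2$ and shrinks $K_3$. Together with Lemma \ref{shape}(3), this gives, for large $r$,
\begin{align*}
K_2(a_k)&\subset K_2(a_{t_i})\ \ (k\le t_i),&K_3(a_k)&\subset K_3(a_{t_i})\ \ (k\ge t_i),\\
K_1(a_k)&\subset K_1(a_{t_1})\ \ (k\le t_1),&K_1(a_k)&\subset K_1(a_{t_4})\ \ (k\ge t_4).
\end{align*}
Thus $\Pi_2$ is already the product over $k\ge t_i$, and $\Pi_3$ is the product over $k\le t_i$. Likewise, $\Pi_1$ is the product over $k\ge t_1$, and also the product over $k\le t_4$.

In particular, $\Pi$ is right-invariant under $K_1(a_{t_4})K_3(a_{t_4})$, and left-invariant under $K_1(a_{t_1})K_2(a_{t_1})$. For large $r$, uniformly in the path, the first group contains $b\omega b^{-1}$ for any given $\omega\in N^+$, and the second contains any given element of $N^-$. This proves (2).

For (3), let $i\in\{1,4,5\}$ and $\delta=s_i-s_0$. Delete the step $s_0$ which follows time $t_0$. Insert a step $s_i$, at time $t_1$ if $i=1$ and at time $t_4$ otherwise. The new path again has length $r$. By the description of $\Pi$ above, the map
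\[
\Psi\big((\omega_1,\omega_2,\omega_3)\,b\big)=(\omega_1',\ \delta\omega_2\delta^{-1},\ \omega_3)\,(b+\delta)
\]
sends $\cT_r$ into $\tB_r\cap\{b^3>0\}$. Here $\omega_1'=s_1\omega_1s_1^{-1}$ if $i=1$, and $\omega_1'=\omega_1$ otherwise.

The map $\Psi$ preserves Haar measure. Indeed, for $i=1$ the two conjugations have moduli $2^4$ and $2^{-4}$, and for $i=4,5$ they are trivial. By (1), $\Psi$ therefore changes $\mu_r^+$ by $o(1)$. It induces left translation by $\delta$ on $G/N^+$, and right translation by $\delta$ on $G/N^-$. Inversion turns the latter into a left translation. Since the three vectors $\delta$ generate $A$, (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{ergodic}}
The groups $\Gamma$ and $G$ are amenable. By Calder\'on's transference principle (\cite{C68}; see also \cite{N06}), the weak-type inequalities proved above hold in all their probability-preserving actions. So we may assume that $f$ is bounded. Since $B_r$ is invariant under $\Gamma\cap K$ for $r\ge1$, we may assume that $f$ is too.

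Induce the action to a right action of $G$ on $\tilde X=\Gamma\backslash(X\times G)$, and put $\varphi[x,k]=f(x)$ for $k\in K$. Then $\varphi$ is bounded and $K$-invariant, and its average over $[x,k]\tB_r$ is $\beta_rf(x)$. By Lemma \ref{invariance}(1), it suffices to show that the $\mu_r^\pm$-averages of $\varphi$ converge almost everywhere to $\E(\varphi\,|\,G)$, the conditional expectation on the $G$-invariant sets. We treat $\mu_r^+$. The argument for $\mu_r^-$ is the same, with $N_3$ in place of $N_2$.

The function $\varphi-\E(\varphi\,|\,N^+)$ is an $L^2$-limit of finite sums of functions $\psi-\psi(\cdot\,\omega)$, with $\psi$ bounded and $\omega\in N^+$. By Lemma \ref{invariance}(2) and the maximal inequality, its averages tend to zero almost everywhere. So we may assume that $\varphi$ is also $N^+$-invariant.

Write the elements of $G/N^+$ as $b\zeta$, with $b\in A$ and $\zeta\in N_2$. A path of deficiency $d$ only produces elements with $\zeta\in H_{105d,105d}$. By the count in Proposition \ref{growth}, the distribution of $\zeta$ under $\mu_r^+$ is therefore tight, uniformly in $r$. Up to an arbitrarily small uniform error, the average of $\varphi$ at $\tilde x$ is thus a sum, over a fixed finite set of cosets $\zeta K_2(0)$, of expressions
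\[
\sum_{b\in A}w_r^\zeta(b)\,\varphi^\zeta(\tilde xb),\qquad\varphi^\zeta=\varphi(\cdot\,\zeta).
\]
The weights $w_r^\zeta$ are supported in $|b|_\infty\le100r$, and are $O(r^{-3})$ by Proposition \ref{growth}. By Lemma \ref{invariance}(3), they are asymptotically invariant in $\ell^1(A)$. Approximating by coboundaries and using Wiener's maximal inequality for $\Z^3$, we see that each expression equals
\[
\|w_r^\zeta\|_1\,\E(\varphi^\zeta\,|\,A)(\tilde x)+o(1)
\]
for almost every $\tilde x$.

Each $N_p$ is contracted by some element of $A$. So, by Mautner's lemma, $A$-invariant functions in $L^2(\tilde X)$ are $G$-invariant. Hence $\E(\varphi^\zeta\,|\,A)=\E(\varphi\,|\,G)$ for every $\zeta$, and the theorem follows.
\qed

\section{Products and remaining problems}

\subsection{Products}
We prove Corollary \ref{product}. Let $\Gamma'$ have a finite symmetric generating set $S'$, and choose $k$ with $|S'|\le2^{400k-1}$. Generate $\Gamma'\times\Gamma$ by $S'$ in the first factor and by $S^k$ in the second.

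The ball of radius $r$ is the union of the sets $S'_s\times B_{k(r-s)}$, $0\le s\le r$, where $S_s'$ is the sphere of radius $s$ in $\Gamma'$. By the growth estimate in Theorem \ref{main}, the $s$-th set makes up a proportion $\lesssim2^{-s}$ of the ball. So the maximal function of $f$ is $\lesssim\sum_s2^{-s}\cM(\sigma_s|f|)$, where $\sigma_s$ is the average over $S_s'$ and $\cM$ acts in the second variable. Theorem \ref{main} and \eqref{weak} complete the proof.
\qed

\subsection{Remaining problems}
Our results concern one generating set of $\Gamma$, and we make no claim about the others. The proof uses the commutator of the Heisenberg group in an essential way, through Lemma \ref{heis}(1). We do not know whether a metabelian group of exponential growth can satisfy the weak-type $(1,1)$ inequality for some word metric. Nor do we know whether a group of intermediate growth can do so.

\begin{thebibliography}{GGHM88}

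\bibitem[ADY96]{ADY} J.-Ph. Anker, E. Damek and C. Yacoub, \textit{Spherical analysis on harmonic $AN$ groups}. Ann. Scuola Norm. Sup. Pisa 23 (1996), 643--679.

\bibitem[BNW08]{BNW} L. Bartholdi, M. Neuhauser and W. Woess, \textit{Horocyclic products of trees}. J. Eur. Math. Soc. 10 (2008), 771--816.

\bibitem[B72]{B} G. Baumslag, \textit{A finitely presented metabelian group with a free abelian derived group of infinite rank}. Proc. Amer. Math. Soc. 35 (1972), 61--62.

\bibitem[C53]{C53} A. P. Calder\'on, \textit{A general ergodic theorem}. Ann. of Math. 58 (1953), 182--191.

\bibitem[C68]{C68} A. P. Calder\'on, \textit{Ergodic theory and translation-invariant operators}. Proc. Nat. Acad. Sci. USA 59 (1968), 349--353.

\bibitem[CR88]{CR} M. Christ and J. L. Rubio de Francia, \textit{Weak type $(1,1)$ bounds for rough operators, II}. Invent. Math. 93 (1988), 225--237.

\bibitem[F26]{F} K. Fujiwara, \textit{Counterexamples to Hardy--Littlewood maximal inequalities on solvable groups}. arXiv:2610.08121.

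\bibitem[FN25]{FN} K. Fujiwara and A. Nevo, \textit{Hardy--Littlewood maximal operator on spaces with exponential volume growth}. arXiv:2505.07682.

\bibitem[GGHM88]{GGHM} G. Gaudry, S. Giulini, A. Hulanicki and A. M. Mantero, \textit{Hardy--Littlewood maximal functions on some solvable Lie groups}. J. Austral. Math. Soc. Ser. A 45 (1988), 78--82.

\bibitem[G68]{G} R. F. Gundy, \textit{A decomposition for $L^1$-bounded martingales}. Ann. Math. Statist. 39 (1968), 134--138.

\bibitem[L01]{L} E. Lindenstrauss, \textit{Pointwise theorems for amenable groups}. Invent. Math. 146 (2001), 259--295.

\bibitem[NT10]{NT} A. Naor and T. Tao, \textit{Random martingales and localization of maximal inequalities}. J. Funct. Anal. 259 (2010), 731--779.

\bibitem[N06]{N06} A. Nevo, \textit{Pointwise ergodic theorems for actions of groups}. Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006, 871--982.

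\bibitem[RT91]{RT} R. Rochberg and M. Taibleson, \textit{Factorization of the Green's operator and weak-type estimates for a random walk on a tree}. Publ. Mat. 35 (1991), 187--207.

\bibitem[STW04]{STW} A. Seeger, T. Tao and J. Wright, \textit{Singular maximal functions and Radon transforms near $L^1$}. Amer. J. Math. 126 (2004), 607--647.

\bibitem[SW69]{SW} E. M. Stein and N. J. Weiss, \textit{On the convergence of Poisson integrals}. Trans. Amer. Math. Soc. 140 (1969), 35--54.

\bibitem[Str81]{Str} J.-O. Str\"omberg, \textit{Weak type $L^1$ estimates for maximal functions on non-compact symmetric spaces}. Ann. of Math. 114 (1981), 115--126.

\bibitem[T15]{T} T. Tao, \textit{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}. Forum Math. Sigma 3 (2015), e27.

\bibitem[Wi39]{Wi} N. Wiener, \textit{The ergodic theorem}. Duke Math. J. 5 (1939), 1--18.

\end{thebibliography}
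\end{document}
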